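\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Srd}{\mathcal{S}_{\mathcal{R}_d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Mating anti-polynomials with anti-Hecke groups]{Mating all anti-polynomials having connected Julia set with anti-Hecke groups}
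\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every antiholomorphic polynomial with connected Julia set can be mated with the anti-Hecke group of the same degree, the mating being an algebraic correspondence. This settles the antiholomorphic form of the Bullett--Freiberger conjecture as originally posed, for polynomials rather than parabolic rational maps. Nothing is assumed about local connectivity, renormalization or indifferent cycles. We show that a parabolic petal can be inserted along a fixed external ray whenever its landing point has a separation property, even if recurrent critical orbits accumulate there. A count of critical points, special to orientation-reversing maps, shows that at least two fixed rays always qualify.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble}
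Bullett and Penrose \cite{BP} discovered that one algebraic correspondence can act as a quadratic polynomial on part of the sphere and as the modular group on the rest. Bullett and Freiberger \cite[\S 3]{BF} conjectured that, with Hecke groups in place of the modular group, \emph{every} polynomial with connected Julia set occurs in such a mating.

Lyubich, Mazor and Mukherjee \cite{PartI,PartII} developed the antiholomorphic side of this subject. There the group is the anti-Hecke group $\pmb{\Gamma}_d$, generated by the reflections in the sides of a regular ideal $(d+1)$-gon and by its rotation of order $d+1$. The correspondences have the form
\begin{equation}\label{corr_eqn}
z\mapsto w\iff \frac{f(w)-f(1/\overline z)}{w-1/\overline z}=0,
\end{equation}
where $f$ is a polynomial of degree $d+1$ that is injective on $\overline{\D}$ and has exactly one critical point on the unit circle. Their dynamics is carried by the Schwarz reflection $\sigma$ of the domain $f(\D)$. The class of these reflections with connected non-escaping set $K(\sigma)$ is denoted by $\Srd$.

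In this paper we prove the Bullett--Freiberger conjecture in this setting.

\subsection{Earlier work}
The group contains parabolic elements, whereas a polynomial is expanding on its basin of infinity. Quasiconformal surgery therefore cannot produce the mating. Two ways around this have been used.

The first is to replace polynomials by rational maps with a completely invariant parabolic basin. This \emph{parabolic version} of the conjecture was proved in \cite{BL} for the modular group, in \cite{PartI} for anti-Hecke groups, and in \cite{BLLM} for Hecke groups. In degree two, Petersen and Roesch \cite{PR} related such holomorphic maps to polynomials.

The second is to keep the polynomial and restrict its critical orbits. Bullett and Ha\"issinsky \cite{BH} treated a class of quadratic polynomials containing the Collet--Eckmann ones. Semi-hyperbolic anti-polynomials were treated in \cite[Theorem~C]{PartI}, using the David surgery of \cite{LMMN}. The most general result we know is that of Luo, Lyubich and Mukherjee \cite{LLM}. It covers maps that are geometrically finite, and maps that are at most finitely renormalizable with all cycles repelling. It leaves out Cremer and Siegel cycles, infinitely renormalizable maps, and attracting or parabolic cycles coexisting with recurrent Julia critical points.

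\subsection{Main results}
We write $K(p)$ for the filled Julia set of $p$. As in \cite{LLM}, a correspondence is a \emph{mating} of $p$ and $\pmb{\Gamma}_d$ if it acts as the group on an invariant open set, and the complement consists of two copies of $K(p)$ on which a forward and a backward branch are conjugate to $p$. The conjugacies are homeomorphisms, conformal or anti-conformal in the interior.

\begin{thmx}\label{A}
Let $p$ be an anti-polynomial of degree $d\geq2$ with connected Julia set. There are $\sigma\in\Srd$ and an orientation-preserving homeomorphism of $\widehat\C$ that maps $K(p)$ onto $K(\sigma)$, is conformal in the interior of $K(p)$, and conjugates $p|_{K(p)}$ to $\sigma|_{K(\sigma)}$. The associated correspondence \eqref{corr_eqn} is a mating of $p$ and $\pmb{\Gamma}_d$.
\end{thmx}

The cusp of the group has to be attached to the landing point $\beta$ of one of the $d+1$ fixed external rays. We call $\beta$ \emph{shielded} if, for small $r$, the iterated preimages of the disk $B(\beta,r)$ cannot be chained into a long path starting at $\beta$ (Definition~\ref{shield_def}). Let $\cF_d$ be the family of parabolic anti-rational maps recalled in \S\ref{parab_subsec}, and let $\cK(R)$ be the filled Julia set of $R\in\cF_d$.

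\begin{thmx}\label{B}
Let $p$ be as in Theorem~\ref{A}, and suppose that a fixed ray lands at a shielded point $\beta$, repelling or parabolic. There are $R\in\cF_d$ and an orientation-preserving homeomorphism $\Psi$ of $\widehat\C$ that maps $K(p)$ onto $\cK(R)$, is conformal in the interior of $K(p)$, and conjugates $p|_{K(p)}$ to $R|_{\cK(R)}$. It sends $\beta$ to the marked parabolic point.
\end{thmx}

\begin{thmx}\label{C}
Let $p$ be as in Theorem~\ref{A}. At least two of the $d+1$ fixed rays of $p$ land at shielded points. If $p$ has no irrationally indifferent cycle of period two, then all of them do.
\end{thmx}

Theorem~\ref{C} is proved in \S\ref{shield_sec}, and Theorems~\ref{B} and~\ref{A} in \S\ref{surgery_sec}.

\subsection{Special features of the problem and comments on the proofs}

\subsubsection{Counting critical points}
A fixed point of an antiholomorphic map is never irrationally indifferent, and at most two fixed rays land at it. So the fixed rays have at least $(d+1)/2$ landing points, while there are only $d-1$ critical points. We show that each unshielded landing point uses up two critical points. The first comes from an irrationally indifferent $2$-cycle. If there were no second one, that cycle would belong to a quadratic-like map, and the Mother Hedgehog Theorem of Dudko and Lyubich \cite{DL} would give a contradiction.

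\subsubsection{Surgery}
We modify $p$ in a sector around the ray, following Ha\"issinsky's parabolic surgery \cite{Hai}. The resulting Beltrami coefficient is unbounded in all iterated preimages of the sector. These preimages need not have uniform geometry, and the coefficient need not be of David class when $\beta$ is parabolic. We integrate it by proving that the solutions for truncated coefficients are equicontinuous, using nested annuli as in \cite{HT} and Lehto's divergence condition \cite[Chapter~20]{AIM}.

The main estimate (Proposition~\ref{metric_prop}) bounds a weighted capacity by a constant plus a small multiple of itself. Nice neighborhoods built from clusters of preimages are due to Rivera-Letelier \cite{RL}. The degree bound for first landing maps is standard in puzzle theory; see \cite{KSS}. Charging a path for the diameters of the small sets it meets is borrowed from Schramm's transboundary extremal length \cite{Sch}.

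\subsection{What remains open}
We do not prove that \emph{every} fixed ray can carry the cusp, nor that the mating is unique. The count has no holomorphic counterpart, and the holomorphic Bullett--Freiberger conjecture is not settled here.

\section{Background and prior results}

\subsection{Notation}
Throughout, $p$ is a monic anti-polynomial of degree $d\geq 2$ with connected filled Julia set $K$, Julia set $J$ and Green function $G$. Iterates are written $p^n$, and $P=p^2$ is a holomorphic polynomial. We call a fixed point of $p$ repelling or parabolic if it is so for $P$. A \emph{closed ray} is an external ray together with its landing point.

We use freely the local theory of fixed points, the classification of Fatou components and the landing theorems in \cite{Mil}. In particular, periodic rays land at repelling or parabolic points. Each such point is the landing point of finitely many rays, at least one, and these are periodic with a common period.

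Area is denoted by $|\cdot|$. For a simply connected domain $W$, we write $\B_W(z,\ell)$ for the hyperbolic ball of radius $\ell$ about $z$.

\subsection{Parabolic anti-rational maps and correspondences}\label{parab_subsec}
Put
$$
b(z)=\frac{(d+1)z^d+(d-1)}{(d-1)z^d+(d+1)},\qquad B_d(z)=b(\overline z).
$$
An anti-rational map $R$ of degree $d$ belongs to $\cF_d$ if $\infty$ is a parabolic fixed point with a marked immediate basin that is simply connected and completely invariant, and on which $R$ is conformally conjugate to $B_d|_{\D}$. The complement of this basin is $\cK(R)$.

\begin{theorem}[{\cite[Theorems~A,~B]{PartI}}]\label{partI_thm}
For each $R\in\cF_d$ there are $\sigma\in\Srd$ and a quasiconformal homeomorphism of $\widehat\C$ that conjugates $R|_{\cK(R)}$ to $\sigma|_{K(\sigma)}$ and is conformal in the interior of $\cK(R)$. The associated correspondence \eqref{corr_eqn} is a mating of $R$ and $\pmb{\Gamma}_d$.
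\end{theorem}

\subsection{Fixed points and invariant continua}
The first three statements below hold for every polynomial $P$ with connected Julia set. Let $\Gamma$ be the union of those closed fixed rays of $P$ whose landing point is shared with another fixed ray. The components of $\C\setminus\Gamma$ are called \emph{regions}.

\begin{theorem}[{\cite[Theorem~3.3]{GM}}]\label{GM_thm}
Each region contains exactly one object of the following two kinds: a fixed point of $P$ at which no fixed ray lands, or an invariant immediate parabolic basin.
\end{theorem}

\begin{theorem}[{\cite[Theorem~7.5.2]{BFMOT}, without exit continua}]\label{BFMOT_thm}
Let $X\subset K$ be a non-degenerate full continuum with $P(X)\subset X$ that contains every Fatou component it meets. Then $X$ contains an invariant parabolic basin, or a fixed point that is neither repelling nor parabolic, or a repelling or parabolic fixed point at which a non-fixed ray lands.
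\end{theorem}

\begin{theorem}[{\cite[Theorem~B]{BOPT}}]\label{BOPT_thm}
Let $Z$ be a non-degenerate full continuum with $P(Z)=Z$ that is a component of $P^{-1}(Z)$. Suppose that $Z$ contains all immediate basins of the attracting and parabolic periodic points lying in $Z$. Then $Z$ is the filled Julia set of a polynomial-like restriction of $P$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{DL}}]\label{DL_thm}
A quadratic polynomial with an irrationally indifferent fixed point has a compact invariant set that contains the critical point and on which the polynomial is a homeomorphism.
\end{theorem}

We also use two further results. Bounded attracting and parabolic Fatou components of polynomials are Jordan domains \cite{RY}. By the Shrinking Lemma \cite{LM}, if a domain is not contained in a rotation domain, then the images of any compact subset under univalent branches of $P^{-n}$ on that domain have diameters tending to $0$, uniformly as $n\to\infty$.

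\subsection{Distortion for maps of bounded degree}

\begin{lemma}\label{koebe_lem}
Let $g:W\to V$ be a proper holomorphic or antiholomorphic map of degree at most $N$ between simply connected hyperbolic domains, and let $z\in W$.
\begin{enumerate}[leftmargin=8mm]
\item The component of $g^{-1}(\B_V(g(z),\ell))$ containing $z$ contains $\B_W(z,\ell)$ and lies in $\B_W(z,\ell')$, where $\ell'$ depends only on $\ell$ and $N$.
\item If $A\subset\B_V(g(z),1)$ has hyperbolic area at most $\epsilon$, then $g^{-1}(A)\cap\B_W(z,1)$ has hyperbolic area at most $\epsilon'(\epsilon,N)$, and $\epsilon'\to0$ as $\epsilon\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inclusion is the Schwarz lemma. For the rest, uniformize so that $g$ is a Blaschke product with $z=g(z)=0$. Blaschke products of degree between $1$ and $N$ fixing $0$ form a compact family for locally uniform convergence. Both claims follow from this compactness.
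\end{proof}

\section{Shielded fixed points}\label{shield_sec}

\subsection{Clusters and barriers}
Let $\beta$ be the landing point of a fixed ray of $p$, and write $B_r=B(\beta,r)$. Fix $r_0$ so small that $p$ is injective on $B_{3r_0}$, and that every point other than $\beta$ whose orbit stays in $\overline{B_{r_0}}$ lies in a parabolic basin of $\beta$. For small $r$ put
$$
O_r=p^{-1}(B_r)\setminus\overline{B_{2r_0}},\qquad L_r=\bigcup_{n\geq0}p^{-n}(O_r).
$$
As $r\to0$, the open set $O_r$ shrinks to $\beta^\sharp=p^{-1}(\beta)\setminus\{\beta\}$. This is a finite set of non-periodic points of $J$.

\begin{definition}\label{shield_def}
The \emph{cluster} $C_r$ is the component of $B_r\cup L_r$ containing $\beta$. The point $\beta$ is \emph{shielded} if $\diam C_r\to0$ as $r\to0$.
\end{definition}

Let $X=\bigcap_r\overline{C_r}$, so that $\beta$ is shielded exactly when $X=\{\beta\}$. If $M$ is a Lipschitz constant for $p$ near $\beta$, then $p(C_r)\subset C_{Mr}$. Hence $p(X)\subset X$.

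A \emph{barrier} is a closed set that does not contain $\beta$ and whose forward orbit stays away from $\beta^\sharp$. A barrier misses $C_r$ for small $r$. Thus $X$ lies in the closure of the complementary component containing $\beta$.

Every closed disk in the Fatou set is a barrier, since its orbit accumulates on $J$ only at periodic points. Therefore $X\subset J$. Let $\widehat X$ be the union of $X$ and its bounded complementary components, each of which is a Fatou component. Then $\widehat X$ is a full continuum in $K$ with $p(\widehat X)\subset\widehat X$.

\begin{lemma}\label{neutral_lem}
Let $X'\subset\widehat X$ be a non-degenerate full continuum with $P(X')\subset X'$ that contains every Fatou component it meets. Then $X'$ contains an irrationally indifferent fixed point of $P$.
\end{lemma}

\begin{proof}
We exclude the other possibilities in Theorem~\ref{BFMOT_thm}.

Suppose that $a\in X'$ is fixed by $P$ and that the rays landing at $a$ are not. Then $a\neq\beta$, and the closed rays at $a$ form a barrier. So $X'\setminus\{a\}$ lies in one of the sectors between them. Near $a$, the map $P$ takes this sector to a different one. This contradicts $P(X')\subset X'$.

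Suppose that $X'$ contains a $P$-invariant attracting or parabolic component $U$. Then $\partial U\subset X$. As $U$ is a Jordan domain, $P|_{\overline U}$ is conjugate to a Blaschke product. Choose two distinct periodic points $a_1,a_2\in\partial U\setminus\{\beta\}$ that are repelling both for $P$ and for this model. Join them by an arc in $U$ whose ends are invariant under the local inverses of the return maps. Add a periodic ray at each $a_i$. The orbit of the resulting line accumulates on $J$ only at periodic points, so the line is a barrier. It has points of $\partial U$ on both sides, a contradiction.
\end{proof}

\subsection{Localization to a sector}
The map $p$ commutes with $P$ and is a local homeomorphism at the fixed points of $P$ in $J$. Hence $p(\Gamma)=\Gamma$. The components of $\C\setminus p^{-n}(\Gamma)$ are the \emph{pieces} of depth $n$, and the points of $p^{-n}(\Gamma)\cap K$ are the \emph{vertices} of depth $n$. Each component of the complement of a closed piece is bounded by two rays and their common landing point.

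Let $N_n$ be the union of the closed pieces of depth $n$ that contain $\beta$. It is a neighborhood of $\beta$, and both $N_{n+1}$ and $p(N_{n+1})$ lie in $N_n$.

Rays landing at preimages of $\beta$ are not barriers, so $X$ might pass through such vertices. The next lemma shows that this alone cannot make $X$ non-degenerate.

\begin{lemma}\label{leak_lem}
If $X\neq\{\beta\}$, then $X\cap\bigcap_nN_n\neq\{\beta\}$.
\end{lemma}

\begin{proof}
Suppose instead that $X\cap N_n$ shrinks to $\beta$. Choose $m$ with $X\cap N_m\subset B_{r_0}$. Let $A$ be the finite set of vertices of depth $m$, other than $\beta$, that are iterated preimages of $\beta$. For $a\in A$, let $k(a)$ be minimal with $p^{k(a)}(a)=\beta$.

Choose $\delta>0$ so that each disk $\overline{B(a,\delta)}$ contains no point of $p^{-k(a)}(\beta)$ except $a$. Choose $\delta'>0$ so that each curve $p^{k(a)}(\partial B(a,\delta))$ misses $B_{\delta'}$. Finally choose $n>m$ with $X\cap N_n\subset B_{\delta'}$ and $X\not\subset N_n$.

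Let $r$ be small, so that in particular $\overline{C_r}\cap N_n\subset B_{\delta'}$. Put $L_r^\tau=\bigcup_{j\leq\tau}p^{-j}(O_r)$. Let $\tau$ be minimal such that a path $\gamma\subset(B_r\cup L_r^\tau)\cap N_n$ joins $\beta$ to a point $y\in\partial N_n$. For $0\leq i\leq n-m$ we have
\begin{equation}\label{stay_eqn}
p^i(\gamma)\subset C_{M^ir}\cap N_m\subset B_{r_0}.
\end{equation}

The point $y$ lies on a closed ray of $p^{-n}(\Gamma)$, close to its landing point $a'\in X\cap\partial N_n$. The first $n-m$ images of $a'$ lie in $B_{r_0}$, where $p$ is injective. So $a=p^{n-m}(a')$ differs from $\beta$. Among the finitely many closed rays of $p^{-n}(\Gamma)$, only those landing in $\beta^\sharp$ meet $O_r$. Since $y\in L_r$, it follows that $a\in A$ and that $p^\nu(y)\in B_r$, where $\nu=n-m+k(a)$.

Let $\gamma'$ be the maximal terminal subpath of $\gamma$ that $p^{n-m}$ maps into $\overline{B(a,\delta)}$. For small $r$ it misses $B_r$. By \eqref{stay_eqn} and the choice of $\delta$, its points do not enter $O_r$ before time $\nu-1$. Hence $p^\nu(\gamma')\subset B_r\cup L_r^{\tau-1}$.

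The path $p^\nu(\gamma')$ joins $B_r$ to the complement of $B_{\delta'}$. It lies in $C_r$, so it must leave $N_n$. This contradicts the minimality of $\tau$.
\end{proof}

\begin{corollary}\label{sector_cor}
Suppose that $\beta$ is not shielded. There are nested pieces $Y_n$ of depth $2n$, with $\beta\in\overline{Y_n}$ and $P(Y_{n+1})=Y_n$, such that the following hold.
\begin{enumerate}[leftmargin=8mm]
\item The set $Z=K\cap\bigcap_n\overline{Y_n}$ satisfies $X\cap Z\neq\{\beta\}$.
\item All the $Y_n$ contain an irrationally indifferent fixed point $\alpha$ of $P$.
\item We have $p(\alpha)\neq\alpha$, and the region $Y_0'$ containing $p(\alpha)$ differs from $Y_0$. It contains $p(Y_1)$, and $\beta$ is a common vertex of $Y_0$ and $Y_0'$.
\end{enumerate}
\end{corollary}

\begin{proof}
All rays landing at $\beta$ are fixed by $P$. So at every depth the pieces at $\beta$ are indexed by the sectors of $\Gamma$ at $\beta$, and $P$ preserves the index. (There is a single piece if $\beta\notin\Gamma$.) Lemma~\ref{leak_lem} gives a sector for which (1) holds.

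The boundary of each complementary component of $\overline{Y_n}$ meets $K$ in one point. Hence $Z$ and $\widehat X\cap Z$ are full continua, and Lemma~\ref{neutral_lem} applies to the latter. The resulting point $\alpha$ is not a vertex, which proves (2).

A fixed point of $p$ has non-negative real multiplier for $P$. So $p(\alpha)\neq\alpha$, and $Y_0'\neq Y_0$ by Theorem~\ref{GM_thm}. Finally, $p(Y_1)$ is a piece that contains $p(\alpha)$ and has $\beta$ in its closure.
\end{proof}

\subsection{One critical point is not enough}

\begin{proposition}\label{quad_prop}
In the setting of Corollary~\ref{sector_cor}, the set $Y_0\cup Y_0'$ contains a critical point of $p$. If it contains only one, counted with multiplicity, then $Z$ contains a parabolic vertex of $Y_0$.
\end{proposition}

\begin{proof}
No piece is forward invariant, since the angles of its rays would form a forward invariant proper open subset of the circle. Thus $Y_{n+1}\subsetneq Y_n$. As $\alpha$ is indifferent, the Schwarz lemma shows that $P:Y_{n+1}\to Y_n$ is not univalent. This gives the first claim.

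Suppose now that there is only one critical point, and that no vertex of $Y_0$ in $Z$ is parabolic. We shall prove that $X\cap Z=\{\beta\}$, contrary to Corollary~\ref{sector_cor}.
\smallskip

\noindent\textbf{Step I: A quadratic-like map.}
Each map $P:Y_{n+1}\to Y_n$ has degree two, and $P$ has no critical point on $\partial Y_1$. Therefore
$$
P^{-1}(\overline{Y_n})\cap\overline{Y_1}=\overline{Y_{n+1}},\qquad P^{-1}(Z)\cap\overline{Y_1}=Z.
$$
Near a point of $\partial Y_1$, the map $P$ takes the exterior of $Y_1$ to the exterior of $Y_0$. So $Z$ is a component of $P^{-1}(Z)$.

An attracting or parabolic cycle in $Z$ contains no vertex, by our assumption. It therefore lies in every $Y_n$, together with its immediate basins. By Theorem~\ref{BOPT_thm}, $Z$ is the filled Julia set of a quadratic-like restriction $h$ of $P$. Its two fixed points are $\alpha$ and $\beta$, and $\beta$ is repelling.

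Let $\cP$ be the closure of the critical orbit of $h$. By straightening \cite{DH} and Theorem~\ref{DL_thm}, $h$ is injective on $\cP$. If $\beta\in\cP$, then the other $h$-preimage of $\beta$ lies in $\cP$ too, since an orbit can approach $\beta$ only by way of that point. Hence $\beta\notin\cP$.
\smallskip

\noindent\textbf{Step II: Clusters of $h$ are small.}
Put $\cM_\rho=\bigcup_{i\geq0}h^{-i}(B_\rho)$. We claim that for small $\rho$, the component of $\cM_\rho$ containing $\beta$ lies in $B_{2\rho}$.

Fix $\rho_0$ so that all inverse branches of iterates of $h$ are univalent on $B_{\rho_0}$. A branch that does not fix $\beta$ omits $\beta$. By Koebe's theorem, if such a branch maps $B_{2\rho}$ to a set meeting $B_{2\rho}$, then that set has diameter $O(\rho^2/\rho_0)<\rho/2$. The branches fixing $\beta$ map $B_\rho$ into itself.

We prove the claim for $\bigcup_{i\leq k}h^{-i}(B_\rho)$ by induction on $k$. Let $W$ be a component of the union of those pullbacks of $B_\rho$, of order at most $k$, that omit $\beta$. Let $i\geq1$ be the least order occurring in $W$. Then $h^i(W)$ is a connected subset of $\bigcup_{j\leq k-i}h^{-j}(B_\rho)$ containing $\beta$. By induction it lies in $B_{2\rho}$. So $W$ lies in a pullback of $B_{2\rho}$ that omits $\beta$. If $W$ meets $B_\rho$, then $\diam W<\rho/2$. The claim follows.
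\smallskip

\noindent\textbf{Step III: Pockets.}
Fix $m$ and $\epsilon>0$ so that $\overline{Y_m}\cap\{G\leq\epsilon\}$ lies in the domain of $h$. The \emph{outer pockets} are the components of $\C\setminus\overline{Y_m}$. The \emph{inner pockets of order $j\geq0$} are the finitely many components of
$$
\big(Y_{m+j}\setminus\overline{Y_{m+j+1}}\big)\cap\{G<\epsilon d^{-2j}\}.
$$
The pockets are pairwise disjoint, and $h^j$ maps each inner pocket of order $j$ onto one of order $0$.

The closure of an inner pocket of order $0$ is a full continuum that meets $Z$ in at most one point. Such a point is a vertex, so it is eventually mapped to $\beta$ and is not in $\cP$. By the Shrinking Lemma, the diameters of inner pockets tend to $0$ with their order. All the $Y_n$ agree near $\beta$, so no inner pocket has $\beta$ in its closure. Thus the inner pockets that come close to $\beta$ are small.

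Put $\cL_\rho=\bigcup_{i\geq0}P^{-i}(B_\rho)$. We claim that there is $\rho'\geq\rho$, tending to $0$ with $\rho$, such that
\begin{enumerate}[label=(\alph*),leftmargin=8mm]
\item every point of $\cL_\rho$ outside the pockets lies in $\cM_{\rho'}$;
\item for each pocket $Q$, the set $\partial Q\cap\cL_\rho$ lies in one component of $\cM_{\rho'}$.
\end{enumerate}

Consider first a point $y\in\cL_\rho$ on $\partial Y_m\cup\partial Y_{m+1}$. This set consists of finitely many preperiodic closed rays. For small $\rho$, the ray through $y$ must land at an iterated preimage $a$ of $\beta$. By Step~I, $a\in Z$. Since $G(y)$ is small, $y$ is close to $a$. So $y$ lies in the $h$-pullback of $B_{\rho'}$ containing $a$. We call this fact $(*)$.

For (a), let $z$ lie in no pocket and let $P^i(z)\in B_\rho$. If $z,\dots,P^{i-1}(z)\in\overline{Y_m}$, then $z\in\cM_\rho$. Otherwise $z\in\overline{Y_{m+j}}\setminus\overline{Y_{m+j+1}}$ for some $j<i$, and $G(z)<\epsilon d^{-2j}$. Since $z$ is in no pocket, it lies on $\partial Y_{m+j}$. Now apply $(*)$ to $h^j(z)$.

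For an outer pocket, (b) follows from $(*)$. Let $Q$ be an inner pocket of order $j$. If $h^i(\overline Q)$ meets $B_\rho$ for some $i\leq j$, then $h^i(\overline Q)\subset B_{\rho'}$, and so $\overline Q\subset\cM_{\rho'}$. Otherwise $h^j$ maps $\partial Q\cap\cL_\rho$ into $\cL_\rho\cap(\partial Y_m\cup\partial Y_{m+1})$. Since $h^j(\overline Q)$ has at most one point in $Z$, (b) again follows from $(*)$.
\smallskip

\noindent\textbf{Step IV: Conclusion.}
Let $z\in X\cap Z$, and choose $z_r\in C_r$ with $z_r\to z$. Join $\beta$ to $z_r$ by a path $\gamma$ in $C_r$. Note that $C_r\subset\cL_\rho$ for $\rho=Mr$.

Consider the closed set of times $t$ at which $\gamma(t)$ lies in no pocket. By (a), each such $\gamma(t)$ belongs to a component of $\cM_{\rho'}$. This component is locally constant in $t$, and by (b) it is the same at the two ends of each gap. So it is constant. By Step~II, the last point of $\gamma$ outside the pockets lies in $B_{2\rho'}$.

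Hence either $z_r\in B_{2\rho'}$, or $z_r$ lies in a pocket whose boundary meets $B_{2\rho'}$. If this pocket is inner, it is small. If it is outer, its vertex is $\beta$, and its closure meets $Z$ only at $\beta$. Letting $r\to0$ gives $z=\beta$.
\end{proof}

\subsection{Counting critical points}

\begin{proof}[Proof of Theorem~\ref{C}]
The second assertion is contained in Corollary~\ref{sector_cor}.

For the first, form the graph whose nodes are the regions and the vertices of depth $0$. Join each region to the vertices on its boundary. The rays at any vertex separate the plane, so this graph is a tree.

For each unshielded landing point $\beta$ of a fixed ray of $p$, choose $Y_0$, $Y_0'$, $\alpha$ and $Z$ as in Corollary~\ref{sector_cor}. Assign to $\beta$ the critical points of $p$ in $Y_0\cup Y_0'$. If there is only one, take the parabolic vertex $a\in Z$ given by Proposition~\ref{quad_prop}. Its immediate basins are $P$-invariant. Assign to $\beta$ also a critical point of $p$ from the $p$-cycle of one of them. By Theorem~\ref{GM_thm}, this point lies in a region that contains no irrationally indifferent fixed point of $P$. So each unshielded point receives at least two critical points, counted with multiplicity.

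An assigned critical point determines $\beta$. In the first case its region determines the pair $\{\alpha,p(\alpha)\}$, and $\beta$ is the midpoint of the path in the tree from $Y_0$ to $Y_0'$. In the second case it determines the pair $\{a,p(a)\}$. Here $a$ is a vertex of $Y_0$, and $p(a)$ is a vertex of $Y_0'$. Either $a=p(a)=\beta$, or the path between them is $a,Y_0,\beta,Y_0',p(a)$. Again $\beta$ is the midpoint.

Thus there are at most $(d-1)/2$ unshielded points. Since $p$ reverses the cyclic order of the rays at a fixed point, at most two fixed rays land at each. This accounts for at most $d-1$ of the $d+1$ fixed rays.
\end{proof}

\section{The parabolic model}\label{model_sec}

For $0<a\leq1$, let
$$
\Sigma(a)=\{e^{-x+iy}:\ x>0,\ \text{and}\ |y|<x\ \text{or}\ x>a\}\cup\{0\}.
$$
This is the union of a round disk and a sector with vertex at $1$. It is forward invariant under $z^d$ and $\overline z^d$.

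\begin{lemma}\label{model_lem}
There are $a\in(0,1)$ and a locally quasiconformal homeomorphism $H:\D\to\D$ with the following properties.
\begin{enumerate}[leftmargin=8mm]
\item $B_d(H(z))=H(\overline z^d)$ for $z\notin\Sigma(a)$.
\item $H$ is conformal near $0$. Its dilatation at $z\in\Sigma(a)$ is $O(1+\log^+(1/x))$, where $x=-\log|z|$.
\item $H$ extends to a homeomorphism of $\overline{\Sigma(1)}$ fixing $1$. The set $H(\Sigma(1))$ is forward invariant under $B_d$, and every orbit of $B_d$ in $\D$ enters it.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $H$ commuting with complex conjugation, so it suffices to compare $z^d$ with $b$. Write $\Sigma=\Sigma(1)$.

Normalize the attracting Fatou coordinate of $b$ in $\D$ to vanish at the critical point $0$. Its critical values are then the non-positive integers. So its inverse extends to a real-symmetric univalent map $\psi:\C\setminus(-\infty,0]\to\D$, with $b(\psi(\zeta))=\psi(\zeta+1)$ and $\psi(1)=b(0)$.

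Let $\Pi=\{\operatorname{Re}\zeta\leq\frac12,\ |\operatorname{Im}\zeta|\leq\eta\}$ with $\eta$ large. By the asymptotics of Fatou coordinates, $\psi(\zeta)\to1$ as $\zeta\to\infty$ outside $\Pi$. Hence $\Sigma'=\psi(\C\setminus\Pi)$ is a forward invariant Jordan domain. It contains the critical value, touches $\partial\D$ only at $1$, and absorbs every orbit in $\D$.

Parametrize the sector of $\Sigma$ by $z(s,t)=\exp(-d^{-s}(1-it))$, where $s\geq0$ and $|t|\leq1$. This parametrization is quasiconformal. Write $\frac12-s+i\eta=u(s)e^{i\vartheta(s)}$, and for large $s$ put
$$
H_0(z(s,t))=\psi\big(u(s)e^{it\vartheta(s)}\big).
$$
We have $u'\to1$, $u\vartheta'=O(1/s)$ and $u\vartheta\sim\pi s$. So the dilatation of $H_0$ is $O(s)$.

Extend $H_0$ to a symmetric, piecewise smooth homeomorphism $\overline\Sigma\to\overline{\Sigma'}$ that is quasiconformal on the remaining compact part. We require that $H_0(z(s,\pm1))=\psi(\frac12-s\pm i\eta)$ for all $s\geq0$, that $H_0(0)=b(0)$, and that $H_0$ be conformal near $0$.

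Let $\Sigma_n$ and $\Sigma'_n$ be the $n$-th preimages of $\Sigma$ and $\Sigma'$ under $z^d$ and $b$. They are increasing sequences of Jordan domains exhausting $\D$. Let $H_1:\overline{\Sigma_1}\to\overline{\Sigma'_1}$ be the lift of $H_0$ that fixes $1$. The set $\partial\Sigma\cap\partial\Sigma_1$ consists of the two edges with $s\geq1$ and their common endpoint. There $H_0$ is a conjugacy, so $H_1=H_0$.

Put $H=H_0$ on $\overline\Sigma$. Put $H=H_1$ on $\partial\Sigma_1$ and near the other $d-1$ points where $\overline{\Sigma_1}$ touches $\partial\D$. What remains of $\Sigma_1$ is a Jordan domain compactly contained in $\D$. It and its counterpart in $\Sigma_1'$ have piecewise smooth boundaries without cusps, and we fill in $H$ quasiconformally and symmetrically.

Finally, extend $H$ to each $\Sigma_{n+1}\setminus\Sigma_n$ by lifting. The conjugacy relation then fails only in $\Sigma$ and in a compact subset of $\D$. Choose $a$ so that $\Sigma(a)$ contains this compact set.
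\end{proof}

From now on we fix a fixed ray of $p$ whose landing point $\beta$ is shielded. Let $\phi:\D\to\widehat\C\setminus K$ be the conformal conjugacy from $\overline z^d$ to $p$ that sends the radius $(0,1)$ to this ray. Put $S=\phi(\Sigma(a))$. This set is forward invariant. Outside a compact subset of the basin of infinity, it is within bounded hyperbolic distance of the ray. Hence $\overline S\cap J=\{\beta\}$.

Define a weight $\omega\geq1$ by
$$
\omega=1+\log^+(1/G)\ \text{ on }S,\qquad \omega=1\ \text{ on }K,\qquad \omega=\omega\circ p\ \text{ outside }S.
$$
By Lemma~\ref{model_lem}, the dilatation of $H\circ\phi^{-1}$ is $O(\omega)$.

\begin{lemma}\label{sector_lem}
As $t\to0$, we have $\int_{S\cap B_t}\omega=O(t^2\log(1/t))$.
\end{lemma}

\begin{proof}
Let $S_j=S\cap\{d^{-j-1}\leq G\leq d^{-j}\}$, so that $\omega\asymp j$ on $S_j$. For large $j$, the set $S_{j+1}$ is the local preimage of $S_j$ near $\beta$. If $\beta$ is repelling, then $|z-\beta|\asymp\lambda^{-j}$ on $S_j$ for some $\lambda>1$, and the estimate follows.

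If $\beta$ is parabolic with $q$ petals, the $S_j$ eventually lie in a repelling petal. The Fatou coordinate gives $|z-\beta|\asymp j^{-1/q}$ on $S_j$ and $\diam S_j=O(j^{-1-1/q})$. The integral is at most a constant times $\sum_{j\geq ct^{-q}}j^{-1-2/q}=O(t^2)$.
\end{proof}

\section{Landing maps near a shielded point}

\subsection{Nice disks}
Fix $s$ so small that $C_s\subset B_{r_0}$ and $O_s\cap\overline S=\emptyset$. Since $S$ is forward invariant, $L_s\cap S=\emptyset$. Let $V_r$ be the component of $B_r\cup L_s$ containing $\beta$, with its bounded complementary components filled in. It is a simply connected domain, it increases with $r$, and $\partial V_r\cap L_s=\emptyset$.

\begin{lemma}
The diameter of $V_r$ tends to $0$ as $r\to0$.
\end{lemma}

\begin{proof}
Otherwise there is $\epsilon\in(0,r_0)$ such that, for all small $r$, a path $\gamma_r\subset L_s\cap\overline{B_\epsilon}$ joins $\partial B_r$ to $\partial B_\epsilon$.

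The points of $L_s\cap\partial B_\epsilon$ leave $\overline{B_{r_0}}$ within a bounded time $N$. Indeed, if not, they accumulate at a point whose orbit stays in $\overline{B_{r_0}}$. That point lies in a parabolic basin of $\beta$. All nearby orbits then stay in $B_{2r_0}$ and never reach $O_s$, which is absurd.

Let $i\leq N$ be minimal with $p^i(\gamma_r)\not\subset\overline{B_{r_0}}$. The earlier images miss $O_s$, so $p^i(\gamma_r)\subset L_s$. For small $r$ this path meets $B_s$, and so it lies in $C_s\subset B_{r_0}$. This is a contradiction.
\end{proof}

We consider only those $r$ with $\overline{V_r}\subset B_s$. An \emph{entry} of $z$ to $V_r$ is a time $k\geq1$ with $p^{k-1}(z)\in O_s$ and $p^k(z)\in V_r$. From now on, a \emph{pullback} of $V_r$ means a component $W$ of $p^{-k}(V_r)$ with $p^{k-1}(W)\subset O_s$, and $k$ is its \emph{order}.

The closure of a pullback lies in $L_s$. So it misses $\beta$ and every $\partial V_{r'}$. Consequently:
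\begin{itemize}[leftmargin=6mm]
\item a pullback of $V_r$ that meets $V_{r'}$ is compactly contained in $V_{r'}$;
\item if two pullbacks of $V_r$ meet, the one of lower order contains the other;
\item $\omega=\omega\circ p^k$ on a pullback of order $k$.
\end{itemize}

Let $E_r$ be the union of the pullbacks of $V_r$. Its components are the pullbacks given by first entries, and we call them \emph{landing domains}. Let $\pi_r:E_r\to V_r$ be the first entry map.

Near $\beta$, the local inverse of $p$ maps $S$ into $S$. So an orbit that first meets $S$ close to $\beta$, at a positive time, does so at an entry to $V_r$. Hence
\begin{equation}\label{omega_bdd_eqn}
\omega\ \text{is bounded outside}\ E_r\cup S.
\end{equation}

Put $\Delta=2^{d-1}$. If a simply connected domain is mapped properly by $p^k$, and its images at times $0,\dots,k-1$ are pairwise disjoint, then the degree is at most $\Delta$. This is because each critical point is met at most once.

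\begin{lemma}\label{deg_lem}
The map $\pi_r$ has degree at most $\Delta$ on each landing domain. Its critical values belong to the finite set $\{\pi_r(c):\ c\in E_r\ \text{critical for}\ p\}$.
\end{lemma}

\begin{proof}
If $D$ is a landing domain of order $k$, then $p^i(D)$ is a landing domain of order $k-i$ for each $i<k$. These domains are distinct, hence disjoint, and $\pi_r\circ p^i=\pi_r$ on $D$.
\end{proof}

\subsection{Pullbacks of bounded degree}
Fix one disk $V=V_{r_1}$ and write $\pi=\pi_{r_1}$. The iterates of $\pi$ list the successive entries to $V$. Choose $r_2$ with $V_{r_2}\Subset V$. Let $T$ be the union of $V_{r_2}$ and the finitely many landing domains of $V$ that contain a critical value of $\pi$. Then $T\Subset V$, and each landing domain of $V$ lies in $T$ or is disjoint from $T$.

\begin{lemma}\label{T_lem}
Let $n\geq1$ be minimal with $\pi^n(z)\in T$, and let $W$ be the corresponding pullback of $V$ containing $z$. Then $\pi^n:W\to V$ has degree at most $\Delta$.
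\end{lemma}

\begin{proof}
For $1\leq i<n$, the set $\pi^i(W)$ lies in a landing domain disjoint from $T$. So it contains no critical value of $\pi$. The first $n-1$ steps are therefore univalent, and the last has degree at most $\Delta$.
\end{proof}

Call a point \emph{returning} if it lies in every $E_r$ and is not an iterated preimage of $\beta$. Its orbit accumulates on $\beta^\sharp$, so it belongs to $J$.

\begin{lemma}\label{conical_lem}
Let $x$ be returning. There are pullbacks $W_i\ni x$ of $V$, of orders $k_i\to\infty$, such that $p^{k_i}(x)\in T$ and $p^{k_i}:W_i\to V$ has degree at most $\Delta^2$. For each $\ell$, the balls $\B_{W_i}(x,\ell)$ shrink to $x$.
\end{lemma}

\begin{proof}
The points $\pi^n(x)$, $n\geq1$, accumulate at $\beta$. So they visit infinitely many landing domains of $V$. Let $D$ be one of these, and let $m$ be the first entry with $p^m(x)\in D$. Let $W'$ be the component of $p^{-m}(D)$ containing $x$.

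The sets $p^i(W')$, $0\leq i<m$, are pullbacks of $V$. If two of them met, we would have $p^i(W')\subset p^j(W')$ with $i<j$. Then $m-(j-i)$ would be an earlier entry at which $x$ visits $D$. So they are disjoint, and $p^m:W'\to D$ has degree at most $\Delta$. Now apply Lemma~\ref{T_lem} to $p^m(x)$. Letting $D$ vary gives the $W_i$.

By Koebe's theorem, $\B_{W_i}(x,\ell)$ contains a round disk about $x$ of comparable diameter, and $p^{k_i}$ maps this disk into $V$. All high iterates of a fixed disk about $x$ cover $J$. Hence the diameters tend to $0$.
\end{proof}

\begin{corollary}\label{null_cor}
We have $|E_r|\to0$ as $r\to0$. Moreover, $\bigcap_rE_r$ contains no non-degenerate continuum.
\end{corollary}

\begin{proof}
The domain $V$ contains a disk in the basin of infinity. Let $x$ be returning. By Lemmas~\ref{koebe_lem} and~\ref{conical_lem}, for some fixed $\ell$ each ball $\B_{W_i}(x,\ell)$ contains a hyperbolic ball of definite radius that is mapped into this disk. So $x$ is not a density point of $J$. The returning points thus have zero area, and $|E_r|\to0$.

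A non-degenerate continuum $Y\subset\bigcap_rE_r$ contains a returning point $x$. Given $i$, take $r$ so small that the landing domain of $V_r$ containing $Y$ has order greater than $k_i$. Its image under $p^{k_i}$ is a connected subset of $E_{r_1}$ that meets $T$, so it lies in $T$. By Lemma~\ref{koebe_lem}, $Y\subset\B_{W_i}(x,\ell)$ with $\ell$ independent of $i$. This contradicts Lemma~\ref{conical_lem}.
\end{proof}

\begin{proposition}\label{sparse_prop}
There is a constant $\ell_0$ such that the following hold.
\begin{enumerate}[leftmargin=8mm]
\item For $r\leq r_2$, a landing domain of $V_r$ that meets $V_{r'}$ has hyperbolic diameter at most $\ell_0$ in $V_{r'}$.
\item Given $\theta>0$, for all small $r$ and all $z_0\in V_r$,
$$
|E_r\cap\B_{V_r}(z_0,1)|\leq\theta\,|\B_{V_r}(z_0,1)|.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z$ lie in a landing domain $D$ of $V_r$. Since $V_r\subset T$, Lemma~\ref{T_lem} applies to $z$ and gives a map $\pi^n:W\to V$. The image of $D$ at the corresponding time is $V_r$ or a pullback of $V_r$. It meets $T$, so it lies in $T$. Thus $D\subset W$, and $D$ has bounded hyperbolic diameter in $W$ by Lemma~\ref{koebe_lem}. If $D$ meets $V_{r'}$, then $W\subset V_{r'}$. This proves (1).

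No point of $W$ has an entry to $V_r$ before this time. So $\pi^n(E_r\cap W)\subset V_r\cup E_r$. The area of $V_r\cup E_r$ tends to $0$, and $\pi^n(z)\in T\Subset V$. By Lemma~\ref{koebe_lem}(2) and Koebe's theorem, $z$ is the center of a round disk in $\B_W(z,1)$ in which $E_r$ has density $o(1)$ as $r\to0$, uniformly in $z$.

If $z\in\B_{V_r}(z_0,1)$, then $W\subset V_r$, and this disk lies in $\B_{V_r}(z_0,2)$. The Besicovitch covering theorem gives (2).
\end{proof}

\section{A capacity estimate}

Put $\omega_n=\min(\omega,n)$. We construct a metric that dominates Euclidean distance along paths and whose $\omega_n$-weighted area is bounded independently of $n$.

\begin{proposition}\label{metric_prop}
There is $\ell_1$ such that for each small $r$ there is a constant $c(r)$ with the following property. For every $n$ there is a Borel function $\varrho\geq0$ on $\C$ satisfying:
\begin{enumerate}[leftmargin=8mm]
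\item $\int_\gamma\varrho\,ds\geq\diam\gamma$ for every rectifiable path $\gamma$ that is not contained in a hyperbolic ball of radius $\ell_1$ of a landing domain of $V_r$;
\item for every measurable set $A$,
$$
\int_A\varrho^2\omega_n\leq\int_{A\setminus E_r}\omega+c(r)|A^+|,
$$
where $A^+$ is the union, over all landing domains $D$ of $V_r$, of the hyperbolic $(\ell_1+1)$-neighborhoods of $A\cap D$ in $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\ell=2\ell_0+5$, and let $\ell_1=\ell'(\ell,\Delta)$ be given by Lemma~\ref{koebe_lem}. The constants $c_1,c_2,\dots$ below depend only on $d$ and $\ell$. Write $U=V_r$.

For $z\in U$, consider the Borel metrics $\xi$ supported in $\B_U(z,\ell)$ that give length at least $1$ to every path from $\B_U(z,1)$ to $\partial\B_U(z,\ell)$. Define
$$
\cE=\sup_{z\in U}\ \inf_\xi\int\xi^2\omega_n .
$$
This number is positive, and it is finite because $\omega_n\leq n$.
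\smallskip

\noindent\textbf{Step I: Construction of $\varrho$.}
In each landing domain $D$ of $U$, choose a maximal hyperbolically $1$-separated set of points $z_i$. The balls $\B_i=\B_D(z_i,1)$ cover $D$. Let $\Omega_i$ be the component of $\pi_r^{-1}(\B_U(\pi_r(z_i),\ell))$ containing $z_i$. Then $\B_i\subset\Omega_i\subset\B_D(z_i,\ell_1)$, so the $\Omega_i$ have bounded overlap.

Take a metric for the point $\pi_r(z_i)$ of weighted area at most $2\cE$, and let $\xi_i$ be its pullback to $\Omega_i$. Since $\omega_n=\omega_n\circ\pi_r$, Lemma~\ref{deg_lem} gives $\int\xi_i^2\omega_n\leq2\Delta\cE$. Every path that meets $\B_i$ and leaves $\Omega_i$ has $\xi_i$-length at least $1$. Summing over all landing domains, define
$$
\varrho=\mathbf 1_{\C\setminus E_r}+\sum_i(\diam\B_i)\,\xi_i .
$$

A path $\gamma$ as in (1) is contained in no $\Omega_i$. Therefore
$$
\int_\gamma\varrho\,ds\geq\mathcal H^1(\gamma\setminus E_r)+\sum_{\B_i\cap\gamma\neq\emptyset}\diam\B_i\geq\diam\gamma .
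$$
The last inequality is seen by projecting onto a line through two farthest points of $\gamma$.

The balls $\B_D(z_i,\frac12)$ are disjoint and have area comparable to $(\diam\B_i)^2$. Such a ball lies in $A^+$ whenever $\Omega_i$ meets $A$. By bounded overlap,
\begin{equation}\label{energy_eqn}
\int_A\varrho^2\omega_n\leq\int_{A\setminus E_r}\omega+c_1\cE\,|A^+| .
\end{equation}
It remains to bound $\cE$ independently of $n$.
\smallskip

\noindent\textbf{Step II: Self-improvement.}
Let $z\in U$ and $\delta=\dist(z,\partial U)$. Put $A=\B_U(z,\ell)\setminus\B_U(\beta,1)$.

Every path from $\B_U(z,1)$ to $\partial\B_U(z,\ell)$ has a subpath in $A$ of hyperbolic diameter greater than $\ell_0$. By Proposition~\ref{sparse_prop}(1), this subpath lies in no landing domain. By Koebe's theorem, its Euclidean diameter is at least $\delta/c_2$. Hence $c_2\delta^{-1}\varrho\,\mathbf 1_A$ is a competitor in the definition of $\cE$.

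By \eqref{omega_bdd_eqn}, $\omega$ is bounded on $A\setminus E_r$ by a constant depending on $r$ but not on $z$ or $n$. By Proposition~\ref{sparse_prop}, we have $A^+\subset E_r\cap\B_U(z,\ell+\ell_0)$ and $|A^+|\leq c_3\theta\delta^2$. So \eqref{energy_eqn} yields
$$
\cE\leq c'(r)+c_4\theta\,\cE ,
$$
with $c'(r)$ independent of $n$. Take $\theta=1/(2c_4)$, which is possible for all small $r$. Since $\cE$ is finite, $\cE\leq2c'(r)$.
\end{proof}

\section{Surgery and proofs of the main theorems}\label{surgery_sec}

Define $F:\widehat\C\to\widehat\C$ by
$$
F=p\ \text{ on }K,\qquad F=\phi\circ H^{-1}\circ B_d\circ H\circ\phi^{-1}\ \text{ on }\widehat\C\setminus K .
$$
By Lemma~\ref{model_lem}(1), $F=p$ outside $S$. By Lemma~\ref{model_lem}(3), $F(z)\to\beta$ as $z\to\beta$ in $S$, and all $F$-orbits in $\widehat\C\setminus K$ converge to $\beta$. Since $\overline S\cap J=\{\beta\}$, the map $F$ is continuous.

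Let $\mu$ be the Beltrami coefficient of $H\circ\phi^{-1}$, extended by $0$ on $K$. Put $\mu_n=\mu\,\mathbf 1_{\{\omega\leq n\}}$. These coefficients vanish near $\infty$. Let $\Psi_n$ be the quasiconformal solution for $\mu_n$, normalized by $\Psi_n(z)=z+O(1/z)$. By this normalization, $\Psi_n$ and $\Psi_n^{-1}$ are uniformly bounded on bounded sets.

The dilatation of $\Psi_n$ is $O(\omega_n)$. So if a metric $\xi$ gives length at least $1$ to every path of a family $\mathcal G$, then
\begin{equation}\label{mod_eqn}
\operatorname{Mod}\Psi_n(\mathcal G)\leq\mathrm{const}\cdot\int\xi^2\omega_n .
\end{equation}

\subsection{Equicontinuity}

\begin{lemma}
The family $\{\Psi_n\}$ is equicontinuous on $\widehat\C$.
\end{lemma}

\begin{proof}
It is enough to check equicontinuity at each point, and this is clear at $\infty$. For $x\in\C$ we find disjoint nested annuli about $x$ such that the moduli of their $\Psi_n$-images have lower bounds independent of $n$, with divergent sum. Gr\"otzsch's inequality then gives the result.
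\smallskip

\noindent\textbf{Case 1: $x\notin E_r$ for some $r$.}
This includes $x=\beta$. We may take $r$ small, and we use the metric $\varrho$ of Proposition~\ref{metric_prop}.

No landing domain contains $x$. By Koebe's theorem there is $\kappa>1$ such that no path crossing the annulus $A_t=\{t<|z-x|<\kappa t\}$ lies in a hyperbolic ball of radius $\ell_1$ of a landing domain. For the same reason $|A_t^+|=O(t^2)$.

By \eqref{omega_bdd_eqn} and Lemma~\ref{sector_lem}, $\int_{A_t\setminus E_r}\omega=O(t^2\log(1/t))$. Apply \eqref{mod_eqn} to the paths crossing $A_t$, with $\xi=\varrho\,\mathbf 1_{A_t}/((\kappa-1)t)$. We get
$$
\operatorname{mod}\Psi_n(A_t)\geq\frac{\mathrm{const}}{\log(1/t)} .
$$
The sum over $t=\kappa^{-j}$ diverges.
\smallskip

\noindent\textbf{Case 2: $x\neq\beta$ is an iterated preimage of $\beta$.}
Let $k$ be minimal with $p^k(x)=\beta$. Near $x$, orbits avoid $S$ before time $k$, so $\omega_n=\omega_n\circ p^k$. Pull back the small annuli about $\beta$ from Case~1, together with their metrics. The weighted areas are multiplied by the local degree of $p^k$ at $x$.
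\smallskip

\noindent\textbf{Case 3: $x$ is returning.}
Choose hyperbolic balls $T_1\Subset T_2$ about $\beta$ in $V$, with $T\subset T_1$ and with radii differing by more than $\ell_0$. Fix a small $r$. By Proposition~\ref{sparse_prop}(1), no path crossing $T_2\setminus T_1$ lies in a landing domain of $V_r$. So a fixed multiple of $\varrho\,\mathbf 1_{T_2\setminus T_1}$ gives these paths length at least $1$. Its weighted area is bounded independently of $n$.

Take $W_i$ and $k_i$ from Lemma~\ref{conical_lem}. The components of $p^{-k_i}(T_1)$ and $p^{-k_i}(T_2)$ containing $x$ bound an annulus $A_i\subset W_i$. On $W_i$ the degree of $p^{k_i}$ is at most $\Delta^2$, and $\omega_n=\omega_n\circ p^{k_i}$. Pulling back the metric, we find that $\operatorname{mod}\Psi_n(A_i)$ is bounded below independently of $i$ and $n$. The $A_i$ shrink to $x$ by Lemmas~\ref{koebe_lem} and~\ref{conical_lem}, so infinitely many of them are disjoint.
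\end{proof}

\subsection{The limit is a homeomorphism}
Pass to a subsequence along which $\Psi_n$ converges uniformly to a map $\Psi$.

\begin{lemma}
The map $\Psi$ is a homeomorphism of $\widehat\C$.
\end{lemma}

\begin{proof}
A uniform limit of homeomorphisms of the sphere is surjective and has connected fibers. Suppose that some fiber $Y=\Psi^{-1}(y)$ is non-degenerate. By the normalization, $y\neq\infty$ and $Y\subset\C$. By Corollary~\ref{null_cor}, we can fix a small $r$ with $Y\not\subset E_r$.

We have $\Psi_n(Y)\subset B(y,\epsilon_n)$ with $\epsilon_n\to0$. The curves $\Psi_n^{-1}(\partial B(y,t))$, $\epsilon_n<t<1$, surround $Y$ and lie in a fixed disk $A$. None of them lies in a landing domain of $V_r$, because landing domains are simply connected. So each has $\varrho$-length at least $\diam Y$.

By Proposition~\ref{metric_prop}(2), \eqref{omega_bdd_eqn} and Lemma~\ref{sector_lem}, the integral $\int_A\varrho^2\omega_n$ is bounded in $n$. Then \eqref{mod_eqn} bounds $\frac1{2\pi}\log(1/\epsilon_n)$, a contradiction.
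\end{proof}

\subsection{The mating}

\begin{proof}[Proof of Theorem~\ref{B}]
Each $\Psi_n$ is conformal in the interior of $K$, and hence so is $\Psi$. On every compact subset of $\widehat\C\setminus K$ we have $\mu_n=\mu$ for large $n$. Therefore $\Psi\circ\phi\circ H^{-1}$ is a conformal map of $\D$ onto $\mathcal B=\Psi(\widehat\C\setminus K)$. It conjugates $B_d$ to the continuous map $R=\Psi\circ F\circ\Psi^{-1}$.

Outside $\overline S$ we have $F=p$, and $p$ preserves both $\mu$ and $\omega$. So it preserves $\mu_n$, and $\Psi_n\circ p\circ\Psi_n^{-1}$ is antiholomorphic outside $\Psi_n(\overline S)$. In the limit, $R$ is antiholomorphic outside $\Psi(\overline S)$. It is also antiholomorphic on $\mathcal B$. The only remaining point is $\Psi(\beta)$, which is removable by continuity. Thus $R$ is an anti-rational map of degree $d$, and $\Psi$ conjugates $p|_K$ to $R|_{\Psi(K)}$.

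The domain $\mathcal B$ is simply connected and completely invariant, and all its orbits converge to the fixed point $\Psi(\beta)\in\partial\mathcal B$. Periodic points are dense in $\partial\mathcal B=\Psi(J)$. So $\mathcal B$ is an entire Fatou component, and it is an immediate parabolic basin of $\Psi(\beta)$. Compose $\Psi$ with a M\"obius map that sends $\Psi(\beta)$ to $\infty$. Then $R\in\cF_d$ and $\cK(R)=\Psi(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
After an affine conjugation, $p$ is monic. By Theorem~\ref{C}, some fixed ray lands at a shielded point. Theorem~\ref{B} provides $R\in\cF_d$ and $\Psi$. Theorem~\ref{partI_thm} provides $\sigma\in\Srd$, a quasiconformal conjugacy $\Theta$ from $R|_{\cK(R)}$ to $\sigma|_{K(\sigma)}$, and a correspondence that mates $R$ with $\pmb{\Gamma}_d$.

The homeomorphism $\Theta\circ\Psi$ has the required properties. Precomposing with $\Psi$ the conjugacies from $R$ to the branches of the correspondence shows that it is a mating of $p$ and $\pmb{\Gamma}_d$.
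\end{proof}

\end{document}
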